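# An exotic symplectic $S^2\times S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed symplectic 4-manifold that is homeomorphic but not diffeomorphic to $S^2\times S^2$. It is a symplectic sum of two singular quartic del Pezzo surfaces along eight intersecting lines in each. Its quotient by a free involution is an exotic rational homology 4-sphere with fundamental group $\mathbb Z/2$.

## 1. Introduction

**Theorem 1.** *There is a closed symplectic 4-manifold $(X,\omega)$ that is homeomorphic but not diffeomorphic to $S^2\times S^2$. It is not diffeomorphic to $(S^2\times S^2)\#S$ for any homotopy 4-sphere $S$. It has a free involution $\sigma$ with $\sigma^*\omega=-\omega$.*

**Corollary 2.** *The rational homology 4-sphere $X/\sigma$ is homeomorphic, but not diffeomorphic, to one of the two $S^2$-bundles over $\mathbb{RP}^2$ with orientable total space.*

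### Previous results

Baldridge–Kirk [BK] and Akhmedov–Park [AP1] constructed exotic symplectic copies of $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$. Akhmedov–Park [AP2] then reached $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$, which has $b_2=3$.

In signature zero, Baykur–Hamada [BH] obtained exotic copies of $\#_{11}(S^2\times S^2)$ and $\#_9(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$. Baykur [B2] recently reduced both to three summands.

The case of $S^2\times S^2$ is part of Problem 4.3(b) of the K3 problem list, and is recorded as open in [B1]. That paper shows that the candidates proposed in [FPS] and [AP3] are aspherical. A claim that a candidate of Lidman and Piccirillo is simply connected has been withdrawn [W].

The recent preprint [H] discusses non-symplectic smoothings related to connected sums with homotopy spheres. We have not checked its claims and do not use it. Our manifold is symplectic and is not such a connected sum.

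### Method

We use the main idea of [BK], which credits Akhmedov for it in part. One sums blocks that are not simply connected, so that commutation relations on one side of the gluing are imposed on the other side. One then finds enough relations to kill the group, without computing a presentation.

Here the sum is taken along surfaces that intersect. The intersection points are arranged around Lagrangian tori, as in the sums of McDuff–Symington and Symington [MS, S] and the pinwheels of Fintushel–Stern [FS]. We also allow orbifold intersection points, and we prove the gluing statement we need. Gluing a rational surface to itself along a configuration of curves recalls Mumford's construction of a fake projective plane [M].

Our block has eight boundary faces, four of which have nilpotent image in its fundamental group. The gluing forces the image of the whole block group to be nilpotent. This removes the base point difficulties emphasized in [BK], and most of what remains is linear algebra.

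Besides standard facts on del Pezzo surfaces, mapping class groups and Moser's method, we use three theorems.

* **Freedman [F].** Closed simply connected smooth 4-manifolds with isomorphic intersection forms are homeomorphic.
* **Ozsváth–Szabó [OS].** A connected embedded symplectic surface in a closed symplectic 4-manifold minimizes genus in its homology class.
* **Hambleton–Kreck [HK]**, for Corollary 2 only. Closed oriented 4-manifolds with a given finite cyclic fundamental group are classified up to homeomorphism by the intersection form, the $w_2$-type and the Kirby–Siebenmann invariant.

We write $[g,h]=ghg^{-1}h^{-1}$. A group has *class $\le2$* if its commutator subgroup is central.

## 2. The block

### 2.1. A quartic del Pezzo surface

The boundary of the moduli space $\overline M_{0,5}$ consists of ten $(-1)$-spheres $D_{ij}$, $1\le i<j\le5$. Two of them, $D_{ij}$ and $D_{kl}$, meet once transversally if $\{i,j\}\cap\{k,l\}=\emptyset$, and are disjoint otherwise.

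Let $\widetilde Y$ be the blow-up of $\overline M_{0,5}$ at $D_{12}\cap D_{34}$, with exceptional curve $E$. We keep the names $D_{ij}$ for the proper transforms. Concretely, $\widetilde Y$ is $\mathbb{CP}^2$ blown up at the four vertices and the centre of a square. Its only $(-2)$-curves are the two diagonals, $D_{12}$ and $D_{34}$.

The anticanonical map contracts these two curves. Its image is a quartic surface $Y\subset\mathbb{CP}^4$ with two nodes $\mathbb C^2/\pm1$, and the $(-1)$-curves map to lines [D, Chapter 8]. Label the remaining eight boundary curves by $i\in\mathbb Z/8$:
$$(C_0,C_1,\dots,C_7)=(D_{13},D_{25},D_{14},D_{35},D_{24},D_{15},D_{23},D_{45}).$$

In $\widetilde Y$, the curve $C_i$ has three neighbours among the boundary curves. Two are $C_{i\pm1}$. The third is $C_{i+4}$ for even $i$, $D_{34}$ for $i=1,5$, and $D_{12}$ for $i=3,7$.

So in $Y$ the line $C_i$ meets $C_{i-1}$, $C_{i+1}$ and $C_{i+4}$. We call these twelve intersection points *corners*. The two nodes are the corners $C_1\cap C_5$ and $C_3\cap C_7$. Put
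$$N=Y\setminus\bigcup_iC_i=M_{0,5}\cup(E\setminus\{\text{two points}\}).$$
Since $e(M_{0,5})=(-1)(-2)=2$, we have $e(N)=2$.

The permutations of $\{1,\dots,5\}$ preserving $\{\{1,2\},\{3,4\}\}$ act on $Y$. These *symmetries* are transitive on the even-numbered lines, on the odd-numbered lines, and on the pairs $\{C_i,C_{i+1}\}$.

### 2.2. Meridians

Let $m_i$, $n$, $\bar n$ be the positive meridians of $C_i$, $D_{12}$, $D_{34}$. Let $F_i$ be the normal circle bundle of $C_i$ over the pair of pants obtained by removing its three corners.

Since $C_i^2=-1$ in $\widetilde Y$, the group $H_1(F_i)$ is generated by $m_i$ and the meridians of the three neighbours, with the single relation
$$m_i=m_{i-1}+m_{i+1}+\begin{cases}m_{i+4}&i\text{ even},\\ \bar n&i=1,5,\\ n&i=3,7.\end{cases}\tag{1}$$

In $H_1(N)$, the two $(-2)$-curves give $m_3+m_7=2n$ and $m_1+m_5=2\bar n$. The meridian $n+\bar n$ of $E$ vanishes. Hence $H_1(N)$ is generated by $m_0,m_1,m_7,n$, and
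$$\begin{aligned}\bar n&=-n,& m_2&=m_1+n-m_0,& m_3&=2n-m_7,\\ m_4&=m_0-m_1-m_7,& m_5&=-m_1-2n,& m_6&=m_7-m_0-n.\end{aligned}\tag{2}$$

### 2.3. The fundamental group

Let $G=\pi_1(N)$. Let $P_i\subset G$ be the image of $\pi_1(F_i)$, defined up to conjugacy. For a cyclic group $Z$, write $Z^2$ for its subgroup of squares.

**Lemma 3.**

(a) *For even $i$, the group $P_i$ has class $\le2$.*

(b) *Let $\bar G$ be a quotient of $G$ in which the image of $P_1$ has class $\le2$. Then $Z=[\bar G,\bar G]$ is central and cyclic. The commutator subgroup of the image of $P_i$ is $Z$ for odd $i$, and $Z^2$ for even $i$.*

(c) *For every $i$, the images of $P_i$ and $P_{i+1}$ generate $H_1(N)$.*

*Proof.* The group $\pi_1(M_{0,5})$ is the pure mapping class group of a sphere with five punctures. A meridian of $D_{ij}$ is a Dehn twist about a curve enclosing the punctures $i,j$. We use the standard generators and the lantern relation [FM].

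Place the punctures on the equator in the cyclic order $1,3,4,5,2$. The curves surrounding the five equatorial arcs give twists
$$t=T_{13},\quad \bar z=T_{34},\quad y=T_{45},\quad x=T_{25},\quad z=T_{12}.$$
For a non-consecutive pair, let $T_{ij}^\pm$ be the twists about the curves surrounding an arc in the upper or the lower hemisphere.

The five twists and the $T^+_{ij}$ generate the group. Lantern relations express each $T_{ij}^\pm$ in terms of the five twists, so those five already generate. In particular,
$$\{T_{15}^+,T_{15}^-\}=\{(xz)^{-1}\bar z,\ (zx)^{-1}\bar z\},\qquad \{T_{24}^+,T_{24}^-\}=\{(xy)^{-1}t,\ (yx)^{-1}t\}.$$

The group $G$ is obtained by killing the meridian $z\bar z$ of $E$. We may take $P_0=\langle t,x,y\rangle$ and $P_1=\langle x,t,z\rangle$. These two subgroups generate $G$, which proves (c) by symmetry.

Disjointness of arcs gives $[t,x]=[t,y]=[z,y]=[\bar z,x]=1$. So in $G$ the subgroups $\langle x,y\rangle$ and $\langle t,z\rangle$ commute with each other, and
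$$T_{15}^+=T_{15}^-=(xz^2)^{-1}.$$
Also $T_{15}^{\pm}$ commutes with $T_{24}^{\mp}$, again by disjointness. Thus $xz^2$ commutes with both $T_{24}^+$ and $T_{24}^-$. It follows that
$$1=[xz^2,\ yxt^{-1}]=[x,y]\,[z^2,t^{-1}].$$

The element $[x,y]=[t^{-1},z^2]$ lies in both commuting subgroups, so it is central in $G$. Hence it generates $[P_0,P_0]$. This proves (a) by symmetry.

In $\bar G$, the element $\kappa=[t,z]$ commutes with $t$ and $z$ by hypothesis. It also commutes with $x$ and $y$, so it is central, and $[x,y]=\kappa^{-2}$. Therefore $Z=\langle\kappa\rangle$, and (b) holds for $i=0,1$. We now know that $\bar G$ itself has class $\le2$. So the same calculation applies after any symmetry, which gives (b) for all $i$. ∎

### 2.4. Opening the block along its lines

Choose a smooth hyperplane section $B\subset Y$ that misses the corners. It is anticanonical, so it has genus 1 and $B^2=4$. It meets each line $C_i$ transversally in one point, which we call the *marked point* of $C_i$.

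**Lemma 4.** *There is an orbifold Kähler form $\omega$ on $Y$ with the following properties. Each $C_i$ has area 1. Near each corner or marked point there are holomorphic coordinates in which $\omega$ is standard and the two curves through the point are the axes. At a node these are coordinates on the cover $\mathbb C^2\to\mathbb C^2/\pm1$.*

*Proof.* Start with the restricted Fubini–Study form, normalized so that lines have area 1. At each of the points choose coordinates $w=(w_1,w_2)$ in which the two curves are the axes. This is possible at a node because the two lines meet the $(-2)$-curve transversally at distinct points.

Locally the form is $i\partial\bar\partial\varphi$. Here $\varphi$ is smooth, is strictly plurisubharmonic away from $0$, and is even in the case of a node. Replace $\varphi$ by a regularized maximum of
$$\varphi+\epsilon\chi\log|w|^2\qquad\text{and}\qquad \tfrac12|w|^2-K,$$
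where $\chi$ is a radial cutoff equal to 1 near $0$, $\epsilon>0$ is small, and $K$ is large. The new potential is strictly plurisubharmonic. It equals $\varphi$ near the edge of the chart and $\frac12|w|^2-K$ near $0$. Areas are unchanged by Stokes' theorem. ∎

Away from the corners, the symplectic neighbourhood theorem identifies a neighbourhood of $C_i$ with a neighbourhood of the zero section of a Hermitian line bundle. The form there is $\omega|_{C_i}+d(h\alpha)$, where $h$ is $\pi$ times the squared norm and $\alpha$ is a connection form. By the relative version of that theorem, we can make this identification agree with the coordinates of Lemma 4.

Replace the zero section by the circle bundle $F_i\times\{h=0\}$. At a corner, this means passing to the coordinates $(p,\theta)$ given by $w_k=\sqrt{p_k/\pi}\,e^{2\pi i\theta_k}$.

We obtain a compact symplectic manifold with corners $\widehat Y$, with interior $N$, eight faces $F_i$ and twelve corner tori. Each face is a principal circle bundle over a pair of pants of area 1. The restriction of $\omega$ to the face is the pullback of the area form. There are no singular points, since $\pm1$ acts freely on the torus of angles.

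To describe the corners, give $\mathbb R^2\times T^2$ the form $dp_1\wedge d\theta_1+dp_2\wedge d\theta_2$, where $T^2=\mathbb R^2/\mathbb Z^2$. Identify $H_1(T^2)$ with the integer linear functions on $\mathbb R^2$. A *sector of determinant $\delta$* is a convex cone spanned by two primitive integer vectors with determinant $\pm\delta$.

A smooth corner is modelled on a sector of determinant 1. At a node, the lattice $H_1(T^2)$ is enlarged by the half-sum of the two meridians, so the sector has determinant 2. For $\delta=1,2$, all sectors of determinant $\delta$ with ordered rays are equivalent under $GL_2(\mathbb Z)$, and this group acts symplectically on $\mathbb R^2\times T^2$. We conclude:

> **(∗)** Let $S$ be any sector of determinant 1 if $C_i\cap C_j$ is a smooth corner, or of determinant 2 if it is a node. A neighbourhood of the corner torus is symplectomorphic to a neighbourhood of $\{0\}\times T^2$ in $S\times T^2$, with $F_i$ and $F_j$ lying over prescribed rays. The meridians $m_i,m_j$ are the primitive inward normals to these rays. At a node, $(m_i+m_j)/2$ is the meridian of the contracted curve.

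## 3. The symplectic sum

Let $Y'$ be a second copy of $Y$, with the form $-\omega$ and the conjugate complex structure. Its orientation is that of $Y$, and all its meridians are reversed. Everything in Section 2 applies to it.

### 3.1. Arranging the corners

We place the 24 corners of $\widehat Y\sqcup\widehat Y'$ in seven complete fans in $\mathbb R^2$. In the table, the $k$-th sector lies between the $k$-th ray and the next one, counterclockwise. The symbol $(i|j)$ denotes the corner $C_i\cap C_j$, with $F_i$ over the first ray of its sector and $F_j$ over the second. A prime denotes a corner of $Y'$.

$$\begin{array}{c|l|l}
\text{fan}&\text{rays}&\text{sectors}\\ \hline
\Phi_0&(1,0),\ (0,1),\ (-1,0),\ (0,-1)&(4|0),\ (2|1),\ (4|0)',\ (2|1)'\\
\Phi_1&(1,0),\ (0,1),\ (-1,-1)&(7|0),\ (2|3),\ (6|5)'\\
\Phi_2&(1,0),\ (0,1),\ (-1,-1)&(1|0),\ (2|6),\ (3|4)'\\
\Phi_3&(1,0),\ (0,1),\ (-2,-3),\ (-1,-2)&(4|5),\ (7|3)',\ (6|7),\ (5|1)'
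\end{array}$$

The other three fans are the *mirrors* $\Phi_1',\Phi_2',\Phi_3'$. They are obtained by negating the rays and exchanging primed and unprimed corners. The fan $\Phi_0$ is its own mirror.

Every corner occurs exactly once. The sectors $(7|3)$ and $(5|1)$ have determinant 2, and all others have determinant 1, as (∗) requires.

The map
$$\rho(p,\theta)=\bigl(-p,\ \theta+(\tfrac12,0)\bigr)$$
is a free anti-symplectic involution of $\mathbb R^2\times T^2$. For each corner of $Y$, choose a chart as in (∗) for its assigned sector. For the same corner of $Y'$, use this chart followed by $\rho$. The charts belonging to any one fan then fill out a neighbourhood of $\{0\}\times T^2$ in $\mathbb R^2\times T^2$.

Reading across the rays, the faces are paired in four ways:
$$a:F_0\to F_2,\qquad b:F_1\to F_4,\qquad c:F_3\to F_6,\qquad d:F_5\to F_7.$$
Type $a$ pairs two faces of the same block. Types $b,c,d$ pair faces of different blocks. Each type occurs twice, once starting from $Y$ and once from $Y'$. For each of these eight pairs, the fans identify the three ends of one face with the three ends of the other.

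We now compute these identifications on homology. The inward normals $[m_i;m_j]$ of the successive sectors $(i|j)$ are:
$$\begin{array}{ll}
\Phi_0:&[(0,1);(1,0)],\quad [(-1,0);(0,1)],\quad\text{and their negatives};\\
\Phi_1,\Phi_2:&[(0,1);(1,0)],\quad [(-1,0);(-1,1)],\quad [(1,-1);(0,-1)];\\
\Phi_3:&[(0,1);(1,0)],\quad [(-1,0);(-3,2)],\quad [(3,-2);(-2,1)],\quad [(2,-1);(0,-1)].
\end{array}$$
In $\Phi_3$ we have $n=(-2,1)$ in the second sector and $\bar n=(1,-1)$ in the fourth. In a mirror fan all these vectors are negated.

Marking classes on the target face with a star, we obtain
$$\begin{array}{c|llll}
a&m_2^*=-m_0,&m_1^*=m_4,&m_3^*=m_7-m_0,&m_6^*=m_1-m_0,\\
b&m_4^*=-m_1,&m_0^*=m_2,&m_3^*=m_0-m_1,&m_5^*=\bar n-m_1,\\
c&m_6^*=-m_3,&m_5^*=m_2-m_3,&m_2^*=m_4-m_3,&m_7^*=n,\\
d&m_7^*=-m_5,&m_0^*=m_6-m_5,&n^*=m_4-2m_5,&m_6^*=\bar n+m_5.
\end{array}\tag{3}$$
The last three entries of a row come from the three ends. Up to mirrors, these ends lie in $\Phi_0,\Phi_1,\Phi_2$ for $a$; in $\Phi_0,\Phi_2,\Phi_3$ for $b$; in $\Phi_1,\Phi_2,\Phi_3$ for $c$; and in $\Phi_1,\Phi_3,\Phi_3$ for $d$.

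In each row, the coefficients of the fibre class in the last three entries sum to $-2$. So (3) is compatible with relation (1) on the two faces. For example, in row $d$,
$$m_0^*+n^*+m_6^*=(m_6+m_4+\bar n)-2m_5=-m_5=m_7^*.$$
Thus **each row of (3) defines an isomorphism between the first homology groups of the paired faces.**

### 3.2. Gluing the faces

**Proposition 5.** *The identifications near the corners extend over the faces, and give a closed connected symplectic 4-manifold $X=\widehat Y\cup\widehat Y'$ with $e(X)=4$. It has a free anti-symplectic involution $\sigma$. It contains a connected symplectic surface $\Sigma$ of genus 9 with $\Sigma^2=8$.*

*Proof.* This is the argument for the symplectic sum [G], carried out relative to the corners. Let $F,F^*$ be paired faces. Their ends are already identified by maps that preserve the restricted 2-forms and invert the circle actions.

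Near the fibres over the marked points, both sides have coordinates $(w,h,\theta)\in\mathbb C\times[0,\epsilon)\times S^1$, in which $B$ is $\{w=0\}$. Identify the two sides with the two halves of $\mathbb C\times\mathbb R\times S^1$, using $(w,h,\theta)$ on one and $(w,-h,-\theta)$ on the other.

*The base.* We now have area-preserving identifications of the two pairs of pants near their boundary circles and marked points. Extend them to an orientation-preserving diffeomorphism. The total areas agree, so Moser's argument makes the extension area-preserving without changing it near the boundary or the marked point.

*The circle bundle.* Choose a section of $F$. Its three boundary curves have total class zero in $H_1(F)$. Transport them to $F^*$ by the end identifications. Since (3) defines a homomorphism, their total class in $H_1(F^*)$ is also zero.

That total class is, up to sign, the relative Euler number times the fibre class, and the fibre class has infinite order. So the transported section extends over the pair of pants. After a change on a disc, it also agrees with the prescribed identification near the marked point.

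Matching the two sections and inverting the circle action gives a diffeomorphism $F\to F^*$. It extends the given identifications and preserves the restricted 2-forms. It reverses the boundary orientations.

*The collar.* Near the ends and the marked fibre, the two sides already lie in a common symplectic model. In that model the common face has a linear two-sided collar with form $\omega|_F+d(h\alpha)$, where $\alpha$ is a 1-form that is positive on the fibres.

Extend $\alpha$ over $F$, keeping it positive on the fibres. The relative neighbourhood theorem for hypersurfaces extends the collars over $F$ on both sides, with the same expression for the form. We have $h\ge0$ on one side and $h\le0$ on the other. These collars define the smooth structure and the symplectic form across the face, in agreement with the fan models.

Do this for the four pairs that start from $Y$, and use the mirror choices for the other four. The result is a closed connected symplectic manifold $X$. It is the disjoint union of $N$, its copy $N'$, eight circle bundles and seven Lagrangian tori. Hence $e(X)=2e(N)=4$.

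Exchanging the two blocks defines an anti-symplectic involution $\sigma$. It is given by $\rho$ in the fan models. It exchanges all the strata in pairs, except for the torus of $\Phi_0$, on which it is a nontrivial translation. So it is free.

In each block, $B$ becomes a genus 1 surface with eight boundary circles. By our choices at the marked points, these two surfaces join to form a closed connected symplectic surface $\Sigma$. Its Euler characteristic is $-16$, so its genus is 9.

The normal vector fields $\partial/\partial(\operatorname{Re}w)$ agree along the glued circles. They extend over each copy of $B$ with $B^2=4$ zeros, counted with sign. Hence $\Sigma^2=8$. ∎

## 4. The manifold $X$ is simply connected

Let $\Gamma=\pi_1(X)$ act on the universal cover of $X$. Call the components of the preimage of $N\sqcup N'$ *chambers*, and the components of the preimages of the open faces *walls*. Any two chambers are joined by a chain of chambers in which consecutive ones share a wall.

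The stabilizer $G_v\subset\Gamma$ of a chamber $v$ is a quotient of $G$. It acts transitively on the walls of $v$ that lie over $F_i$. Their stabilizers are the conjugates in $G_v$ of the image of $P_i$.

Write $u\xrightarrow{a}v$ for a wall that is an $F_0$-face of $u$ and an $F_2$-face of $v$, and similarly for $b,c,d$. Around each lift of one of the seven tori, the chambers are arranged as in its fan. In particular, $\Phi_1,\Phi_2,\Phi_3$ and their mirrors give cycles of the following forms:
$$\begin{array}{cll}
(\mathrm I)& u\xrightarrow{a}v\xrightarrow{c}w\xrightarrow{d}u,&\text{with corners }(7|0),(2|3),(6|5)\text{ at }u,v,w;\\[3pt]
(\mathrm{II})& u\xrightarrow{a}v,\quad u\xrightarrow{b}w\xrightarrow{c}v,&\text{with corners }(1|0),(2|6),(3|4)\text{ at }u,v,w;\\[3pt]
(\mathrm{III})& v_1\xrightarrow{b}v_2\xrightarrow{d}v_3\xrightarrow{c}v_4,\quad v_1\xrightarrow{d}v_4,&\text{with corners }(5|1),(4|5),(7|3),(6|7)\text{ at }v_1,\dots,v_4.
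\end{array}$$

Every chamber occurs in every position of such a cycle. Every wall occurs in every position that carries its letter. We never assume that the chambers in a cycle are distinct.

### Step 1. The chamber groups have a common commutator subgroup

Every chamber $v$ has a wall $v\xrightarrow{b}w$. Its stabilizer is an image of $P_4$ in $G_w$, so it has class $\le2$ by Lemma 3(a). It is also an image of $P_1$ in $G_v$. Hence Lemma 3(b) applies to every $G_v$, and $Z_v=[G_v,G_v]$ is cyclic.

Now compute the commutator subgroup of the stabilizer of a wall $u\to v$ from both sides. By Lemma 3(b),
$$Z_u^2=Z_v^2\ \text{ for type }a,\qquad Z_u=Z_v^2\ \text{ for types }b,c,\qquad Z_u=Z_v\ \text{ for type }d.$$
In a cycle (I) this gives
$$Z_v=Z_w^2=Z_u^2=Z_v^2.$$
So $Z_v=Z_v^2$ for every chamber $v$, and adjacent chambers have the same $Z_v$. Therefore all the $Z_v$ equal one cyclic subgroup $Z$. It is normal, because $\Gamma$ permutes the $Z_v$ by conjugation.

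Put $A_v=G_v/Z\subset\Gamma/Z$. This is an abelian group, so it is a quotient of $H_1(N)$ or $H_1(N')$ independently of base points. It therefore contains well-defined meridians $m_i(v)$ and $n(v)$, which satisfy (2). Conjugation by $\gamma\in\Gamma$ carries the meridians of $v$ to those of $\gamma v$. Across each wall, the meridians satisfy (3).

Call the image of a wall stabilizer in $\Gamma/Z$ a *wall group*. It lies in the groups $A_u,A_v$ on both sides of the wall. By Lemma 3(c):

> **(∗∗)** The groups of an $F_i$-wall and an $F_{i+1}$-wall of $v$ together generate $A_v$.

### Step 2. The groups $A_v$ lie in one abelian subgroup

For a wall $W$ between $u$ and $v$, put $H(W)=\langle A_u,A_v\rangle$.

In a cycle (I), any two of the three wall groups lie in a common abelian group. So the three together generate an abelian group. By (∗∗), this group contains $A_u$, $A_v$ and $A_w$. It is generated by any two of these, since any two contain all three wall groups between them. Thus the three walls have the same group $H(W)$, and it is abelian.

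In a cycle (II), (∗∗) applies at $u$ and at $w$. It gives $A_u\subset\langle A_v,A_w\rangle$ and $A_w\subset\langle A_u,A_v\rangle$. So the $a$-wall and the $c$-wall have the same group $H(W)$, and it contains that of the $b$-wall.

In particular, every $H(W)$ is abelian. Hence $G_v$ acts trivially by conjugation on $H(W)$ for each wall $W$ of $v$. Since $G_v$ is transitive on the $F_i$-walls of $v$, we conclude:

> **(∗∗∗)** The meridians of the chamber across an $F_i$-wall $W$ of $v$ depend only on $v$ and $i$. The same holds for the group $H(W)$, which we denote by $H_i(v)$.

Placing $v$ at the corners $(7|0)$, $(2|3)$, $(6|5)$ and $(2|6)$ shows that we may define
$$H^+(v)=H_0(v)=H_7(v),\qquad H^-(v)=H_2(v)=H_3(v)=H_5(v)=H_6(v).$$
For a wall $u\to v$ we then have
$$H^+(u)=H^-(v)\ \ (\text{types }a,b),\qquad H^-(u)=H^-(v)\ \ (\text{type }c),\qquad H^-(u)=H^+(v)\ \ (\text{type }d).\tag{4}$$
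For $a,c,d$ this holds by definition. For $b$ it follows from a cycle (II) containing the wall.

**Claim.** *$H^+(v)=H^-(v)$ for every chamber $v$.*

*Proof.* Take a cycle (III) with $v_1=v$, and put $H=H^+(v_1)=H^-(v_2)$. This group contains $A_{v_1}$, $A_{v_2}$ and $A_{v_3}$. By (∗∗) at the corner $(6|7)$, it also contains $A_{v_4}$. So
$$H^-(v_1)=\langle A_{v_1},A_{v_4}\rangle\subset H.$$
It remains to show that $A_{v_4}$ maps onto $H/A_{v_1}$.

Starting from the wall $v_1\xrightarrow{b}v_2$, attach cycles of types (II), (I), (II), (I) in turn. Each shares a wall with the preceding one. This gives chambers $u_1,\dots,u_4$ with
$$v_1\xrightarrow{a}u_1\xleftarrow{c}v_2,\qquad u_1\xrightarrow{d}u_2\xrightarrow{a}v_2,\qquad u_2\xrightarrow{b}u_3\xrightarrow{c}v_2,\qquad v_2\xrightarrow{d}u_4\xrightarrow{a}u_3.$$
These chambers lie across walls of $v_2$ over $F_3,F_2,F_6,F_5$ respectively. So all the $A_{u_k}$ lie in $H^-(v_2)=H$.

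We compute additively in $H/A_{v_1}$. Put $g=n(u_1)$.

1. **At $u_1$.** Row $a$ of (3) gives $m_1=m_2=m_3=m_6=0$. Then (2) gives
$$m_0=g,\qquad m_7=2g,\qquad m_4=-g,\qquad m_5=-2g.$$
Since $H=H_0(v_1)=\langle A_{v_1},A_{u_1}\rangle$, the element $g$ generates $H/A_{v_1}$.

2. **At $v_2$.** Row $b$ gives $m_0=m_3=m_4=m_5=0$. Row $c$ gives $n(v_2)=m_7(u_1)=2g$. Then (2) gives
$$m_7=4g,\qquad m_1=-4g,\qquad m_2=-2g,\qquad m_6=2g.$$

3. **At $u_2$.** Rows $d$ and $a$ give
$$n(u_2)=m_4(u_1)-2m_5(u_1)=3g,\qquad m_1(u_2)=m_6(v_2)-m_2(v_2)=4g.$$

4. **At $u_3$.** Rows $b$ and $c$ give
$$m_5(u_3)=-n(u_2)-m_1(u_2)=-7g,\qquad n(u_3)=m_7(v_2)=4g.$$
By (2), $m_1(u_3)=-m_5(u_3)-2n(u_3)=-g$.

5. **At $u_4$.** Row $a$ gives $m_4(u_4)=m_1(u_3)=-g$.

Both $u_4$ and $v_3$ lie across $F_5$-walls of $v_2$. By (∗∗∗), $m_4(v_3)=-g$. But $m_4(v_3)$ belongs to the group of the wall $v_3\xrightarrow{c}v_4$, since $C_4$ is a neighbour of $C_3$. So it lies in $A_{v_4}$, and $A_{v_4}$ maps onto $H/A_{v_1}$. ∎

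By the Claim and (4), the group $H^\pm(v)$ does not depend on $v$. It is abelian and contains every $A_v$.

### Step 3. The chamber groups generate $\Gamma$

Let $\Gamma_0$ be the subgroup generated by all the $G_v$. It is normal. The complement of the seven tori in $X$ is a graph of spaces with two vertices and eight edges. By van Kampen's theorem, $\Gamma/\Gamma_0$ is the fundamental group of this graph with one 2-cell attached for each fan.

Write $a,b,c,d$ for the edges starting at $Y$, and $a',b',c',d'$ for those starting at $Y'$. The seven relations are
$$aba'b'=1,\qquad acd'=a'c'd=1,\qquad a=bc',\quad a'=b'c,\qquad bd'c=d,\quad b'dc'=d'.$$
To obtain the fundamental group, we also set one path joining the two vertices equal to 1. We choose $b'a=1$.

Put $r=b$ and $s=b'$. The first five relations give
$$a=s^{-1},\quad a'=r^{-1},\quad c=s^{-1}r^{-1},\quad c'=r^{-1}s^{-1},\quad d=sr^2,\quad d'=rs^2.$$
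The last two then give
$$\Gamma/\Gamma_0=\langle r,s\mid s^{-1}r^2s=r^3,\ \ r^{-1}s^2r=s^3\rangle.$$

This is a classical presentation of the trivial group, and we recall the argument. The first relation implies $s^{-2}r^4s^2=r^9$. Conjugating by $r$ and using the second relation gives $s^{-3}r^4s^3=r^9$. So $s$ commutes with $r^9$, and hence $r^4=r^9$.

Thus $r^5=1$, and $s$ commutes with $r^9=r^{-1}$. The first relation now gives $r=1$, and the second gives $s=1$. Therefore $\Gamma=\Gamma_0$.

### Step 4. Conclusion

By Steps 2 and 3, $\Gamma/Z$ is abelian and is generated by meridians. So the meridians of a chamber depend only on whether it lies over $N$ or over $N'$.

Walls of type $a$ join a block to itself. Hence in each block
$$m_2=-m_0,\qquad m_6=m_1-m_0,\qquad m_1=m_4.$$
By (2), the first equation gives $m_1=-n$, and the second then gives $m_7=0$. This holds in both blocks, so the relation $m_7^*=n$ in row $c$ gives $n=0$ in both. Then $m_1=0$, and the third equation gives $m_0=0$.

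The classes $m_0,m_1,m_7,n$ generate $H_1(N)$, so $\Gamma=Z$. Thus $\Gamma$ is cyclic. Since $Z\subset[\Gamma,\Gamma]$, we conclude that
$$\pi_1(X)=1.$$

## 5. Proofs of the main results

*Proof of Theorem 1.* The manifold $X$ is simply connected and has $e(X)=4$, so $H_2(X)\cong\mathbb Z^2$. The involution $\sigma$ preserves orientation and is free. Its Lefschetz number $2+\operatorname{tr}(\sigma_*|H_2)$ is therefore zero, which forces $\sigma_*=-1$ on $H_2(X)$.

Represent a class $\xi\in H_2(X)$ by an immersed surface whose projection to $X/\sigma$ is a generic immersion. The surface meets its $\sigma$-translate transversally, and $\sigma$ permutes the intersection points freely. Hence $\xi^2=-\xi\cdot\sigma_*\xi$ is even.

An even unimodular form of rank 2 is hyperbolic. By Freedman's theorem, $X$ is homeomorphic to $S^2\times S^2$.

A class of square $\pm8$ in $S^2\times S^2$ has the form $(k,l)$ with $|kl|=4$. After reflecting factors if necessary, it is represented by a smooth connected complex curve of genus
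$$(|k|-1)(|l|-1)\le1.$$
The same surfaces represent these classes in $(S^2\times S^2)\#S$, for any homotopy 4-sphere $S$.

By Proposition 5, $X$ contains a connected symplectic surface of square 8 and genus 9. By the theorem of Ozsváth and Szabó, its class has no representative of smaller genus. So $X$ is not diffeomorphic to any $(S^2\times S^2)\#S$, and in particular not to $S^2\times S^2$. ∎

*Proof of Corollary 2.* The quotient $X/\sigma$ is a closed oriented smooth manifold with fundamental group $\mathbb Z/2$ and Euler characteristic 2. So it has $b_2=0$ and vanishing Kirby–Siebenmann invariant. Its universal cover is spin. This leaves two possible $w_2$-types, according to whether $X/\sigma$ itself is spin.

Let $\lambda$ be the nontrivial real line bundle over $\mathbb{RP}^2$. The sphere bundles $S(\lambda\oplus\mathbb R^2)$ and $S(\lambda^{\oplus3})$ have orientable total spaces, fundamental group $\mathbb Z/2$ and $b_2=0$. Both are covered by the standard $S^2\times S^2$. The first is spin and the second is not.

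By the Hambleton–Kreck classification, $X/\sigma$ is homeomorphic to one of them. A diffeomorphism would lift to a diffeomorphism $X\to S^2\times S^2$, contradicting Theorem 1. ∎
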